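\documentclass[12pt,a4paper]{amsart}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ii}{\mathsf{i}}
\newcommand{\vp}{\varphi}
\DeclareMathOperator{\CT}{CT}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Closed formulas for G\"ottsche's series]{Closed formulas for G\"ottsche's series $B_1$ and $B_2$ from a spectral curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

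\begin{abstract}
G\"ottsche's formula for the numbers of nodal curves on a projective surface contains four universal power series. Two of them are expressed through quasimodular forms. The other two, $B_1$ and $B_2$, have been accessible through procedures that produce their coefficients one by one. We prove closed formulas for both: $B_2^2$ is the Mahler measure of an explicit Lambert series, and $B_1$ is a Szeg\H{o}-type constant on an elliptic spectral curve. The proof sums the floor diagrams by Lagrange inversion. This leads to an equilibrium of a half-infinite Calogero--Sutherland chain, which we solve with the help of a Lax pair.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{G\"ottsche's universal series}
Let $S$ be a smooth projective surface with canonical class $K$, and let $\mathcal L$ be a $\delta$-very ample line bundle on $S$. The number of $\delta$-nodal curves in a general $\delta$-dimensional linear subsystem of $|\mathcal L|$ is a universal polynomial $n_\delta(S,\mathcal L)$ in $\mathcal L^2$, $\mathcal LK$, $K^2$ and $c_2(S)$, see \cite{Tz,KST}.

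We use the notation $D=q\frac{d}{dq}$ and
\[
(q)_\infty=\prod_{n\geq1}(1-q^n),\qquad \Delta=q\,(q)_\infty^{24},\qquad G_2=-\frac1{24}+\sum_{w,\ell\geq1}wq^{w\ell},\qquad t=DG_2 .
\]
G\"ottsche \cite{G} conjectured, and Tzeng \cite{Tz} proved using \cite{BL}, that there are universal series $B_1,B_2\in1+q\Q[[q]]$ such that
\begin{equation}\label{eq:GYZ}
\sum_{\delta\geq0}n_\delta(S,\mathcal L)\,t^\delta=\frac{(t/q)^{\chi(\mathcal L)}\,B_1^{K^2}\,B_2^{\mathcal LK}}{(\Delta\, D^2G_2/q^2)^{\chi(\mathcal O_S)/2}} .
\end{equation}
Their first terms are
\begin{equation}\label{eq:data}
B_1=1-q-5q^2+39q^3-345q^4+\cdots,\qquad B_2=1+5q+2q^2+35q^3-140q^4+\cdots .
\end{equation}
These two series do not enter \eqref{eq:GYZ} when $K$ is numerically trivial, and the problem of identifying them goes back to \cite{G}.

\subsection{Combinatorial interpretations}
G\"ottsche obtained \eqref{eq:data} and further coefficients from the Caporaso--Harris recursion. Another approach uses the floor diagrams of Brugall\'e and Mikhalkin \cite{BM}. Fomin--Mikhalkin \cite{FM} and Ardila--Block \cite{AB} used them to prove the polynomiality of Severi degrees. Block, Colley and Kennedy \cite{BCK} recast them as long-edge graphs, and Liu \cite{Liu} proved that the logarithm of the resulting generating series is linear in the widths of the diagram.

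The result closest to ours is due to Liu and Osserman \cite{LO}. They write the coefficients of $B_1$ and $B_2$ through sums over certain graphs, called templates, whose number grows with the order. For the related Segre and Verlinde series of Hilbert schemes, closed formulas for the factors that depend on $K$ were found by G\"ottsche and Mellit \cite{GM}. We are not aware of an earlier closed formula for $B_1$ or for $B_2$.

\subsection{The spectral curve}
Bychkov, Dunin-Barkowski and Shadrin \cite{BDS} write the Bousquet-M\'elou--Schaeffer numbers through Pochhammer symbols, continue these expressions in the integer parameters, and recognize them as the expansion coefficients of a few functions on the curve $X=z/(1+z)^m$. In this way a spectral curve is extracted from the combinatorics.

The weight of a floor diagram is a product of Pochhammer symbols of the same kind, one for each gap between the floors, with $m$ replaced by a non-positive integer (see Remark~\ref{rem:BDS}). We apply Lagrange inversion to all gaps at once. The curve that emerges in the limit of many floors is $\C^*/q^{\Z}$, equipped with the multivalued function
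\begin{equation}\label{eq:phi}
\vp(s)=\sum_{\ell\geq1}\frac{r^{\ell}}{1-q^\ell}\,(s^\ell-s^{-\ell}),\qquad r=q^{1/2}.
\end{equation}
Throughout the paper a prime denotes $s\frac{d}{ds}$, and $\CT$ denotes the constant term in $s$. The deck transformation of $\vp$ is the unique series $s^*=-1/s+O(r)$ in $\Q[s^{\pm1}][[r]]$ with $\vp(s^*)=\vp(s)$. The critical values of $\vp$ on the unit circle are $\pm2\ii R$, where
\begin{equation}\label{eq:R}
R=\frac12\int_0^q\sqrt{D^2G_2}\;\frac{dq}{q}=r\,(1+2q+8q^3+\cdots).
\end{equation}

\subsection{The closed formulas}
Put $\sigma(p)=p^2+4R^2$ and define
\begin{align}
J(s)&=\sum_{w,\ell\geq1}w^3q^{w\ell-1}\left(\frac{s^{\ell/2}-s^{-\ell/2}}{s^{1/2}-s^{-1/2}}\right)^2,\label{eq:J}\\
H(s)&=\sum_{k\in\Z}H_ks^k=\frac14\log\frac{\big(\vp'(s)-\vp'(s^*)\big)^4\,\sigma(\vp(s)+1)\,\sigma(\vp(s)-1)}{16\,\sigma(\vp(s))^2}.\label{eq:H}
\end{align}
Both are power series in $r$ whose coefficients are Laurent polynomials in $s$. For $H$ this is checked in Lemma~\ref{lem:h}.

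\emph{Our main result, Theorem~\ref{thm:main}, is the following pair of identities:}
\begin{align}
B_2&=\exp\Big(\tfrac12\CT\log J(s)\Big),\label{eq:B2}\\
B_1&=\frac{(q)_\infty}{\sqrt{B_2}}\left(\frac{D^2G_2}{q}\right)^{7/48}\left(\frac{q\,(1+16R^2)}{R^2}\right)^{1/16}\exp\Big(-\fr12\sum_{k\geq1}k\,\frac{1+q^k}{1-q^k}\,H_k^2\Big).\label{eq:B1}
\end{align}

Let us compare them with \eqref{eq:data}. We have
\[
J=1+(10+s+s^{-1})\,q+(30+2s+2s^{-1}+s^2+s^{-2})\,q^2+\cdots,
\]
and \eqref{eq:B2} gives $\log B_2=5q-\frac{21}{2}q^2+\frac{200}3q^3+\cdots$. Further, $H_1=r^3+\cdots$, $H_2=-\frac12q+9q^2+\cdots$, $H_3=-r^3+\cdots$, and $H_k=O(q^2)$ for $k\geq4$. Hence the sum over $k$ in \eqref{eq:B1} is $\frac12q^2-14q^3+\cdots$, and $\log B_1=-q-\frac{11}2q^2+\frac{101}3q^3+\cdots$. Both expansions agree with \eqref{eq:data}.

\begin{remark}
Several classical tools enter the proof: Good's inversion formula \cite{Good}; the Lax pair of Moser \cite{Mo}, extended to exponential potentials by Adler \cite{Ad}; the rank one relation of Kazhdan--Kostant--Sternberg \cite{KKS}; and a trace computation in the manner of Helton--Howe \cite{HH}. The matrix integral that we obtain has the same two-body interaction as the model solved in elliptic functions by Kazakov, Kostov and Nekrasov \cite{KKN}. We do not treat the refined series of G\"ottsche and Shende \cite{GS}.
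\end{remark}

\subsection{Organization of the paper}
In Section~\ref{sec:floor} we sum the floor diagrams in terms of the solution of a system of algebraic equations.

In Section~\ref{sec:chain} we let the number of floors grow. This proves \eqref{eq:B2} and expresses $B_1$ through the equilibrium positions of a half-infinite chain of particles.

In Section~\ref{sec:lax} we find an exact integral formula for the elementary symmetric functions of these positions.

In Section~\ref{sec:curve} we evaluate a Gaussian covariance and a determinant on the spectral curve. Section~\ref{sec:main} uses them to compute the asymptotics of the integral and to prove the main theorem.

Appendix~\ref{sec:app} collects the properties of $\vp$ that we need.

\section{Floor diagrams and Lagrange inversion}\label{sec:floor}

In this section we recall the floor diagram formula for one family of toric surfaces and evaluate the sum in it.

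\subsection{Basic definitions}
Fix $c\geq1$. The numbers $0,\dots,c$ are called \emph{gaps}. An \emph{edge} is a pair $(I,w)$, where $I$ is a non-empty interval of gaps and $w\geq 1$ is an integer, with $w=1$ if $I$ contains $0$ or $c$. It is \emph{long} if $w|I|>1$. A \emph{marked edge} is a triple $\epsilon=(I,w,k)$, where $(I,w)$ is a long edge and $k\in I$.

For a finitely supported collection $\mathbf n=(n_\epsilon)$ of non-negative integers put
\[
n_k=\sum_{\epsilon\text{ marked at }k}n_\epsilon,\qquad \lambda_k=\sum_{\epsilon=(I,w,l),\ k\in I}w\,n_\epsilon .
\]
We write $(a)_n=a(a-1)\cdots(a-n+1)$.

\begin{definition}
For $\beta=(\beta_0,\dots,\beta_c)\in\Z^{c+1}$ let
\begin{equation}\label{eq:Nbeta}
N_\beta(t)=\sum_{\mathbf n}\ \prod_{\epsilon=(I,w,k)}\frac{(w^2t^{w|I|-1})^{n_\epsilon}}{n_\epsilon!}\ \prod_{k=0}^c(\beta_k-\lambda_k+n_k)_{n_k}.
\end{equation}
\end{definition}

The terms with $\lambda_k\leq\beta_k$ for all $k$ form the weighted count of $\beta$-extended orderings of long-edge graphs of \cite{Liu,LO}. Indeed, such an ordering places the midpoint of every long edge in one of the gaps that it covers. In the gap $k$ it then arranges the $n_k$ midpoints placed there among $\beta_k-\lambda_k$ indistinguishable midpoints of short edges. A term of order $t^\delta$ has $\lambda_k\leq2\delta$, so the condition $\lambda_k\leq\beta_k$ is automatic if $\beta_k\geq2\delta$.

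Let $0\leq e<\min(b,c)$, and let $(S,\mathcal L)$ be the polarized toric surface of the polygon
\[
0\leq x\leq b,\qquad 0\leq y\leq c,\qquad x+y\leq b+c-e.
\]
It is $\mathbb P^1\times\mathbb P^1$ for $e=0$ and the blow-up of $\mathbb P^1\times\mathbb P^1$ at a point for $e>0$. The width of the polygon at height $k$ is $\beta_k=b-\max(0,k-c+e)$. We have
\begin{equation}\label{eq:inv}
\chi(\mathcal L)=\sum_{k=0}^c(\beta_k+1),\qquad \mathcal LK=-2b-2c+e,\qquad \chi(\mathcal O_S)=1,
\end{equation}
and $K^2=8$ for $e=0$, while $K^2=7$ for $e>0$.

The increments $\beta_k-\beta_{k-1}$ form the word $0^{c-e}(-1)^e$. Its rearrangements correspond to the partitions $\pi$ in a $(c-e)\times e$ box, and $|\pi|$ is the number of inversions. Let $\beta^\pi$ be the sequence that starts at $b$ and has the rearranged increments. Then $d_k=\beta_k-\beta^\pi_k$ are the lengths of the diagonals of $\pi$. In particular, $\sum_kd_k=|\pi|$, and $d_k=0$ for $|k-c+e|\geq|\pi|$.

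The floor diagram formula of \cite{BM,AB}, in the form given in \cite{LO}, specializes as follows.

\begin{proposition}[\cite{BM,AB,LO}]\label{prop:floor}
Fix $N\geq 1$. If all edges of the polygon are sufficiently long, then
\[
\sum_{\delta\geq 0}n_\delta(S,\mathcal L)\,t^\delta\equiv\sum_\pi t^{|\pi|}N_{\beta^\pi}(t)\pmod{t^N}.
\]
\end{proposition}

\subsection{Summation of the Pochhammer symbols}
Recall that $t=DG_2=q+O(q^2)$. Consider the system of equations
\begin{equation}\label{eq:system}
t=\sum_{(I,w):\,k\in I}w^2\prod_{l\in I}(qz_l)^w,\qquad k=0,\dots,c,
\end{equation}
where the sum runs over all edges, long or not. It can be rewritten as
\begin{equation}\label{eq:fixed}
z_k=\frac tq-\sum_{\substack{(I,w)\text{ long}\\ k\in I}}w^2q^{w|I|-1}\prod_{l\in I}z_l^w ,
\end{equation}
so it has a unique solution $z_k=z_k^{(c)}\in1+q\Q[[q]]$. Define the matrix $\mathbf J^{(c)}=1+O(q)$ by
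\[
\mathbf J^{(c)}_{kl}=\sum_{(I,w):\,k,l\in I}w^3q^{w|I|-1}\prod_{j\in I}z_j^w .
\]

\begin{proposition}\label{prop:lagrange}
For every $\beta\in\Z^{c+1}$ we have
\[
N_\beta(t)=\frac{(t/q)^{\sum_k(\beta_k+1)}}{\det\mathbf J^{(c)}}\ \prod_{k=0}^c\big(z_k^{(c)}\big)^{-\beta_k}.
\]
\end{proposition}

\begin{proof}
Introduce variables $Y_0,\dots,Y_c$ and put
\[
\Psi_k(Y)=\sum_{\substack{(I,w)\text{ long}\\ k\in I}}w^2t^{w|I|-1}\prod_{l\in I}(1-Y_l)^w .
\]
We have $(\beta-\lambda+n)_n/n!=[Y^n](1-Y)^{\lambda-\beta-1}$. Hence the multinomial theorem turns \eqref{eq:Nbeta} into
\[
N_\beta=\sum_{n_0,\dots,n_c\geq0}[Y_0^{n_0}\cdots Y_c^{n_c}]\prod_k(1-Y_k)^{-\beta_k-1}\Psi_k(Y)^{n_k}.
\]
By Good's formula \cite{Good}, this is the value of
\[
\frac{\prod_k(1-Y_k)^{-\beta_k-1}}{\det(\delta_{kl}-\partial\Psi_k/\partial Y_l)}
\]
at the solution of $Y_k=\Psi_k(Y)$. Substitute $1-Y_k=qz_k/t$. The equation $1=(1-Y_k)+\Psi_k$ becomes \eqref{eq:system}, where the term $1-Y_k$ accounts for the edge $(\{k\},1)$. Moreover,
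\[
\delta_{kl}-\frac{\partial\Psi_k}{\partial Y_l}=\frac qt\cdot\frac{\mathbf J^{(c)}_{kl}}{1-Y_l}.
\]
The claim follows.
\end{proof}

\begin{remark}\label{rem:BDS}
Suppose that there is one gap and one marked edge, of weight $w=1-m$ and counted with a variable $X$. The same computation gives
\[
\sum_{n\geq 0}\binom{\beta+mn}{n}X^n=\frac{(1+z)^{\beta+1}}{1-(m-1)z},\qquad X=\frac z{(1+z)^m}.
\]
For $\beta=-m$ this is, up to sign, the function $\xi_0$ of \cite[Section~3]{BDS}. Thus Proposition~\ref{prop:lagrange} extends the expansion of the $\xi$-functions to several variables.
\end{remark}

\section{The half-infinite chain}\label{sec:chain}

In this section we express $B_1$ and $B_2$ through the limit of \eqref{eq:system} as $c\to\infty$.

\subsection{Locality}
The system \eqref{eq:system} also makes sense for two infinite sets of gaps. The first is $\Z$, with no restriction on the weights. In this case the solution is $z_k=1$, because $t=\sum_{w,\ell}\ell w^2q^{w\ell}$. The second is $\Z_{\geq0}$, with $w=1$ whenever $0\in I$. From now on $z_k$, without a superscript, denotes the solution for $\Z_{\geq0}$.

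\begin{lemma}\label{lem:local}
Suppose that two of these systems have the same edges inside the window $[k-N+1,k+N-1]$. Then the $k$-th components of their solutions agree modulo $q^N$.
\end{lemma}

\begin{proof}
We use induction on $N$ and equation \eqref{eq:fixed}. Edges with $|I|>N$ do not contribute modulo $q^N$. The other edges through $k$ lie in the window. Such an edge, if long, carries the factor $q^m$ with $m=w|I|-1\geq1$, and $|l-k|\leq m$ for all $l\in I$. By induction the $l$-th components agree modulo $q^{N-m}$.
\end{proof}

In particular, $z_k\equiv1\pmod{q^k}$, so the products
\[
Z_0=\prod_{k\geq0}z_k,\qquad Z_1=\prod_{k\geq0}z_k^{\,k}
\]
converge. Also, for $c$ large compared with $N$ and $k\leq c/2$, we have $z^{(c)}_{c-k}=z_k^{(c)}\equiv z_k\pmod{q^N}$.

\subsection{Comparison with G\"ottsche's formula}

\begin{proposition}\label{prop:Z}
We have $B_2=Z_0$ and $B_1=(q)_\infty Z_1$. Moreover, formula \eqref{eq:B2} holds.
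\end{proposition}

\begin{proof}
Fix $N$. All congruences are modulo $q^N$, and all edges of the polygons are assumed to be long enough.

Take $e=0$. Propositions~\ref{prop:floor} and \ref{prop:lagrange}, together with \eqref{eq:GYZ} and \eqref{eq:inv}, give
\begin{equation}\label{eq:rect}
\frac{Z_0^{-2b}}{\det\mathbf J^{(c)}}\equiv\frac{B_1^8\,B_2^{-2b-2c}}{(\Delta D^2G_2/q^2)^{1/2}} .
\end{equation}
The dependence on $b$ shows that $Z_0\equiv B_2$. The dependence on $c$ shows that
\[
\Tr\log\mathbf J^{(c+1)}-\Tr\log\mathbf J^{(c)}\equiv2\log B_2 .
\]
We have $\mathbf J^{(c)}_{kl}=O(q^{|k-l|})$, so modulo $q^N$ the entry $(\log\mathbf J^{(c)})_{kk}$ depends only on the entries whose indices are within distance $N$ of $k$. By Lemma~\ref{lem:local}, the entries near either end do not depend on $c$. Away from the ends,
\[
\mathbf J^{(c)}_{kl}\equiv\sum_{w,\ell\geq1}w^3q^{w\ell-1}\max(0,\ell-|k-l|)=[s^{l-k}]J(s).
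\]
Therefore increasing $c$ by one increases the trace by $\CT\log J$. This proves \eqref{eq:B2}.

Now take $e>0$, with the same $b$ and $c$. If $|\pi|<N$, then $\beta^\pi$ differs from $\beta$ only in gaps where $z_k^{(c)}\equiv1$. Hence $t^{|\pi|}N_{\beta^\pi}\equiv q^{|\pi|}N_\beta$, and the sum over $\pi$ produces the factor $1/(q)_\infty$. Counting the gaps from the top, we find
\[
\prod_{k=0}^c\big(z_k^{(c)}\big)^{b-\beta_k}\equiv\prod_{k\geq0}z_k^{e-k}=Z_0^e/Z_1 .
\]
So the left-hand side of \eqref{eq:rect} gets multiplied by $Z_0^e/((q)_\infty Z_1)$. By \eqref{eq:inv} the right-hand side gets multiplied by $B_2^e/B_1$. Thus $B_1\equiv(q)_\infty Z_1$.
\end{proof}

\subsection{The equilibrium equations}
Put
\[
x_j=q^jz_0z_1\cdots z_{j-1}\quad(j\geq1),\qquad W(\xi)=\sum_{w\geq1}w^2\xi^w=\frac{\xi(1+\xi)}{(1-\xi)^3}.
\]
Note that $W(1/\xi)=-W(\xi)$ as rational functions. Let $e_n$ be the $n$-th elementary symmetric function of $x_1,x_2,\dots$.

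\begin{proposition}\label{prop:chain}
For all $i\geq1$ we have
\begin{equation}\label{eq:equil}
\sum_{j\geq 1,\ j\neq i}W(x_j/x_i)=x_i .
\end{equation}
For every $N$ and all sufficiently large $n$,
\begin{equation}\label{eq:enlimit}
q^{-n(n+1)/2}\,e_n\equiv B_2^{\,n}/B_1\pmod{q^N}.
\end{equation}
\end{proposition}

\begin{proof}
In terms of the $x_j$, equation \eqref{eq:system} for the gap $k\geq 0$ reads
\[
t=\sum_{j>k}x_j+\sum_{1\leq i\leq k<j}W(x_j/x_i).
\]
The difference of the equations for the gaps $i$ and $i-1$ is \eqref{eq:equil}.

By Proposition~\ref{prop:Z} we have $x_j/(B_2q^j)=\prod_{k\geq j}z_k^{-1}$. The product of these ratios over all $j\geq1$ is $1/Z_1$. The monomials of $e_n$ correspond to the partitions $\pi$ with at most $n$ parts. For large $n$, the ratio of such a monomial to $x_1\cdots x_n$ is congruent to $q^{|\pi|}$ modulo $q^N$. Hence the left-hand side of \eqref{eq:enlimit} is congruent to $B_2^n/((q)_\infty Z_1)=B_2^n/B_1$.
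\end{proof}

Equation \eqref{eq:equil} describes an equilibrium of the hyperbolic Calogero--Sutherland system in an exponential external potential.

\section{The Lax pair}\label{sec:lax}

In this section we compute $e_n$ for every $n$.

\subsection{Two commutation relations}
We work with matrices over $\Q[[r]]$ indexed by the positive integers. Call $T$ \emph{local} if $T_{ij}=O(r^{|i-j|})$, and \emph{small} if $T_{ij}\to0$ in the $r$-adic topology as $i+j\to\infty$. A product of a local and a small matrix is small, and its trace does not depend on the order of the factors.

If $T$ is local and the limits $\lim_{i\to\infty}T_{i,i+k}$ exist, we call $\sum_k s^k\lim_i T_{i,i+k}$ the \emph{symbol} of $T$. The symbol of a product is the product of the symbols.

Let $X=\diag(x_1,x_2,\dots)$, and let $v$ be the column vector with entries $\sqrt{x_j}=r^j(1+O(q))$. For $i\neq j$ put
\[
L_{ij}=\frac{\sqrt{x_ix_j}}{x_i-x_j},\qquad A_{ij}=\frac{\sqrt{x_ix_j}\,(x_i+x_j)}{2(x_i-x_j)^2},
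\]
and put $L_{ii}=0$, $A_{ii}=-\sum_{k}L_{ik}^2$. The matrices $L$ and $A$ are local, while $X$ and $vv^T$ are small.

\begin{lemma}\label{lem:lax}
We have $X-[L,X]=vv^T$ and $[L,A]=X$.
\end{lemma}

\begin{proof}
The first identity is immediate. For the second, put $u_i=\log x_i$, $\mathsf l(u)=1/(2\sinh\frac u2)$ and $\mathsf m(u)=\cosh\frac u2/(4\sinh^2\frac u2)$. Then $L_{ij}=\mathsf l(u_i-u_j)$ and $A_{ij}=\mathsf m(u_i-u_j)$ for $i\neq j$, as rational functions of the $\sqrt{x_i}$. We have
\[
\mathsf l(u)\mathsf m(\tilde u)-\mathsf m(u)\mathsf l(\tilde u)=\frac{\sinh\frac{u-\tilde u}2}{8\sinh^2\frac u2\sinh^2\frac{\tilde u}2}=\mathsf l(u+\tilde u)\big(\mathsf l(\tilde u)^2-\mathsf l(u)^2\big).
\]
Hence for $i\neq j$,
\[
[L,A]_{ij}=L_{ij}\Big(\sum_{k\neq i,j}(L_{kj}^2-L_{ik}^2)+A_{jj}-A_{ii}\Big)=0 .
\]
On the diagonal, $[L,A]_{ii}=2\sum_{k\neq i}L_{ik}A_{ik}=\sum_{k\neq i}W(x_k/x_i)$, which equals $x_i$ by \eqref{eq:equil}.
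\end{proof}

\subsection{The spectral measure}

\begin{proposition}\label{prop:moments}
For every polynomial $f$ we have $v^Tf(L)\,v=\frac12\CT\big[f(\vp)\,(\vp')^2\big]$.
\end{proposition}

\begin{proof}
Let $F$ be a primitive of $f$. By Lemma~\ref{lem:lax} and the cyclicity of the trace,
\[
v^Tf(L)v=\Tr\big(f(L)X\big)=\Tr\big(f(L)[L,A]\big)=\Tr[F(L),A].
\]
In the sum of the first $n$ diagonal entries of $[F(L),A]$, the terms with both indices at most $n$ cancel. Thus
\begin{equation}\label{eq:boundary}
\Tr[F(L),A]=\lim_{n\to\infty}\sum_{i\leq n<j}\big(F(L)_{ij}A_{ji}-A_{ij}F(L)_{ji}\big).
\end{equation}
Since $x_{i+\ell}/x_i\to q^\ell$, the symbol of $L$ is $\vp$, and the symbol of $A$ is
\[
\mathsf A(s)=\mathrm{const}+\sum_{\ell\geq1}\frac{r^\ell(1+q^\ell)}{2(1-q^\ell)^2}(s^\ell+s^{-\ell}).
\]
For each $\ell\leq n$ there are $\ell$ pairs $i\leq n<j$ with $j-i=\ell$. So \eqref{eq:boundary} equals
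\[
\sum_{\ell\in\Z}\ell\cdot[s^\ell]F(\vp)\cdot[s^{-\ell}]\mathsf A=\CT\big[f(\vp)\,\vp'\,\mathsf A\big].
\]
A comparison of coefficients gives $\mathsf A'=D\vp$. By Lemma~\ref{lem:phi}(b), $\mathsf A=\frac12\vp'-\frac12\vp^2+\mathrm{const}$. The last two terms contribute the constant term of a derivative, which is zero.
\end{proof}

\begin{theorem}\label{thm:integral}
Write $p_i=\vp(s_i)$. For every $n\geq1$,
\begin{equation}\label{eq:en}
e_n=\frac1{n!}\CT_{s_1,\dots,s_n}\ \prod_{i=1}^n\frac{\vp'(s_i)^2}2\ \prod_{i<j}\frac{-(p_i-p_j)^2}{1-(p_i-p_j)^2}.
\end{equation}
\end{theorem}

\begin{proof}
Since $L=O(r)$, the first identity of Lemma~\ref{lem:lax} gives
\[
X=\sum_{k\geq0}(\operatorname{ad}L)^k(vv^T)=\sum_{a,b\geq 0}\gamma_{ab}\,L^avv^TL^b,\qquad\text{where}\quad\sum_{a,b}\gamma_{ab}\,p^a\tilde p^{\,b}=\frac1{1-p+\tilde p}.
\]
By Proposition~\ref{prop:moments},
\[
\Tr X^k=\CT_{s_1,\dots,s_k}\prod_{i=1}^k\frac{\vp'(s_i)^2/2}{1-p_i+p_{i+1}},\qquad p_{k+1}=p_1 .
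\]
Express $e_n$ through the power sums $\Tr X^k$ as a sum over permutations. This gives
\[
e_n=\frac1{n!}\CT_{s_1,\dots,s_n}\prod_{i=1}^n\frac{\vp'(s_i)^2}2\cdot\det\Big(\frac1{1-p_i+p_j}\Big)_{i,j=1}^n,
\]
and Cauchy's determinant formula finishes the proof.
\end{proof}

\section{Functions on the spectral curve}\label{sec:curve}

In this section we prepare the ingredients for the asymptotics of \eqref{eq:en}. All series below converge for small $r$. We may therefore prove identities between them by taking $r$ small and positive.

\subsection{The weight}
By Lemma~\ref{lem:phi}, $\vp$ maps the unit circle two-to-one onto the slit $\mathcal I=[-2\ii R,2\ii R]$. We parametrize a neighborhood of the slit by
\[
p=\ii Ry,\qquad y=\tau+\tau^{-1}.
\]
A function $f$ of $y$ has two expansions,
\[
f=\hat f_0+\sum_{k\geq1}\hat f_k(\tau^k+\tau^{-k})=\sum_{k\in\Z}f_ks^k,
\]
where in the second one we substitute $y=\vp(s)/(\ii R)$. Define
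\[
\mathfrak a(f)=\hat f_0,\qquad \mathfrak e(f)=\tfrac14\big(f(2)+f(-2)\big),
\]
and
\[
G(y,\tilde y)=-\log\big(1+R^2(y-\tilde y)^2\big)=-\log\big(1-(p-\tilde p)^2\big).
\]
We write $G\mathfrak a$ and $G\mathfrak e$ for the functions of $y$ obtained by applying these functionals in the variable $\tilde y$.

\begin{lemma}\label{lem:h}
There is a series $h\in r\C[y][[r]]$ such that
\begin{equation}\label{eq:h}
e^{2h}=\frac{(\vp'(s)-\vp'(s^*))^2}{4\sigma(\vp(s))}.
\end{equation}
It satisfies $H=h-G\mathfrak e$ and
\begin{equation}\label{eq:edge}
\mathfrak e(h)=\frac18\log\frac{D^2G_2}q-\frac14\log\frac Rr .
\end{equation}
For every polynomial $f$,
\begin{equation}\label{eq:measure}
\frac12\CT\big[f\cdot(\vp')^2\big]=R^2\int_{-2}^2f(y)\,e^{h(y)}\,\frac{\sqrt{4-y^2}}{2\pi}\,dy .
\end{equation}
Finally, $H_k=H_{-k}$ for all $k$.
\end{lemma}

\begin{proof}
We have
\[
\frac{\vp(s)-\vp(\tilde s)}{r(s-\tilde s)}=1+\frac1{s\tilde s}+O(r).
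\]
Hensel's lemma gives the existence and uniqueness of the root $\tilde s=s^*$, and the implicit function theorem gives its convergence near $|s|=1$. The substitution $s\mapsto s^*$ is an involution of $\C[s^{\pm1}][[r]]$ that fixes the two critical points of $\vp$. Its invariants are $\C[y][[r]]$. This follows by induction on the order in $r$, since the invariants of $s\mapsto-1/s$ are the polynomials in $s-1/s$.

The series $(\vp'(s)-\vp'(s^*))^2/R^2$ is invariant, vanishes at $y=\pm2$, and equals $4(4-y^2)$ modulo $r$. Since $\sigma(p)=R^2(4-y^2)$, this proves the existence of $h$. The symmetry $\vp(1/s)=-\vp(s)$ shows that $h$ is even in $y$. We have $G\mathfrak e=-\frac14\log(\sigma(p+1)\sigma(p-1))$. Hence $H=h-G\mathfrak e$, and $H$ is invariant under $s\mapsto1/s$.

Let $s_+$ be the critical point with $\vp(s_+)=2\ii R$, and put $a_2=\vp''(s_+)$. For $s=s_+e^\varepsilon$ with $\varepsilon\to0$ we have $\vp'(s)-\vp'(s^*)\sim2a_2\varepsilon$ and $\sigma(\vp)\sim2\ii Ra_2\varepsilon^2$. So $e^{2h(2)}=a_2/(2\ii R)=\sqrt{D^2G_2}/R$ by Lemma~\ref{lem:phi}(c), which gives \eqref{eq:edge}.

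The left-hand side of \eqref{eq:measure} is $\frac1{4\pi\ii}\oint_{|s|=1}f\,\vp'\,d\vp$. Combining the two arcs that cover $\mathcal I$, we rewrite it as $\frac R{4\pi}\int_{-2}^2f\,|\vp'(s)-\vp'(s^*)|\,dy$. By \eqref{eq:h} this is the right-hand side.
\end{proof}

\subsection{The covariance}
For $k,l\geq1$ let $\hat G_{kl}$ be the coefficient of $(\tau^k+\tau^{-k})(\tilde\tau^l+\tilde\tau^{-l})$ in $G$. Then $\hat G_{kl}=O(r^{k+l})$, and for small $r$ these entries decay exponentially. Put $C=\diag(1,2,3,\dots)$ and define
\[
V(f,g)=\sum_{k,l\geq1}\hat g_k\,\big(C(1-\hat GC)^{-1}\big)_{kl}\,\hat f_l,\qquad \mathcal D=\det(1-\hat GC).
\]
The bilinear form $V$ is symmetric.

\begin{proposition}\label{prop:cov}
For $f,g\in\C[y][[r]]$ we have
\[
V(f,g)=\sum_{k\neq0}\frac{k}{1-q^k}\,f_k\,g_{-k}.
\]
\end{proposition}

\begin{proof}
We may assume that $f$ and $g$ are polynomials. The function
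\[
U(s)=\sum_{k\neq0}\frac{f_ks^k}{1-q^k}
\]
is holomorphic near the annulus $q\leq|s|\leq1$. On the unit circle it satisfies $U(s)-U(qs)=f-f_0$. By Lemma~\ref{lem:phi}(d) we can regard $U$ as a bounded holomorphic function of $p$ outside $\mathcal I\cup(\mathcal I+1)$. Write $U=\Phi(p)+\tilde\Phi(p)+\mathrm{const}$, where $\Phi$ is holomorphic outside $\mathcal I$, $\tilde\Phi$ is holomorphic outside $\mathcal I+1$, and both vanish at infinity.

Let $p_\pm$ denote the two sides of the slit at a point $p$. If $s$, approached from the annulus, corresponds to $p_\pm$, then $qs$, approached from the annulus, corresponds to $(p+1)_\mp$. Therefore, for both signs,
\[
\Phi(p_\pm)+\tilde\Phi(p)-\Phi(p+1)-\tilde\Phi((p+1)_\mp)=f-f_0 .
\]
The difference of these two equations shows that $\Phi(p)+\tilde\Phi(p+1)$ has no jump across $\mathcal I$. This function is bounded and vanishes at infinity, so it is zero. Thus
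\begin{equation}\label{eq:RH}
\Phi(p_+)+\Phi(p_-)-\Phi(p+1)-\Phi(p-1)=f-f_0,\qquad p\in\mathcal I .
\end{equation}

Expand $\Phi=\sum_{k\geq1}c_k\tau^{-k}$ for $|\tau|\geq1$, and consider the functional
\[
\mathfrak m(g)=\sum_{k\geq1}kc_k\hat g_k=-\frac1{2\pi\ii}\oint g\,d\Phi,
\]
where the contour encircles $\mathcal I$ counterclockwise. Integration by parts and Cauchy's formula give $\mathfrak m(\log(p-\cdot\,))=-\Phi(p)$ for $p$ away from $\mathcal I$. Hence $\mathfrak m(G(y,\cdot\,))=\Phi(p+1)+\Phi(p-1)$.

Taking the coefficients of $\tau^k+\tau^{-k}$ in \eqref{eq:RH}, we get $(1-\hat GC)c=\hat f$, so $V(f,g)=\mathfrak m(g)$. In the integral for $\mathfrak m(g)$ we may replace $\Phi$ by $U$, because $\tilde\Phi$ is holomorphic near $\mathcal I$. The positively oriented unit circle goes around $\mathcal I$ clockwise. So $V(f,g)=\frac1{2\pi\ii}\oint_{|s|=1}g\,dU$, which is the asserted sum.
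\end{proof}

\subsection{The determinant}

\begin{proposition}\label{prop:det}
We have
\[
\frac12\log\mathcal D=\log(q)_\infty+\frac1{48}\log\frac{D^2G_2}q-\frac18\log\frac Rr .
\]
\end{proposition}

\begin{proof}
The determinant depends on $q$ only through $R$. Put $\mathcal T=R\partial_R(-\frac12\log\mathcal D)$. Then $\mathcal T$ is obtained by applying $\frac12V$, viewed as a linear functional on functions of two variables, to
\[
R\partial_RG=-2+\frac1{1+p-\tilde p}+\frac1{1-p+\tilde p}.
\]
Since $V$ is symmetric and $\vp(qs)=\vp(s)+1$, Proposition~\ref{prop:cov} gives
\[
\mathcal T=\sum_{k\neq0}\frac k{1-q^k}\,[s^k\tilde s^{-k}]\frac1{\vp(qs)-\vp(\tilde s)}=\sum_{k\neq0}\frac{kq^k}{1-q^k}\,\rho_k .
\]
Here $\rho_k$ is the coefficient of $a^kb^{-k}$ in the Laurent expansion of $1/(\vp(a)-\vp(b))$ in the region $q<|a|<|b|<1$. This function is holomorphic there, since $\vp$ is injective on the annulus.

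Consider
\[
\mathcal K(u)=\frac1{2\pi\ii}\oint\frac1{\vp(a)-\vp(au)}\,\frac{da}a,
\]
taken over a circle on which both $a$ and $au$ lie in the annulus. The function $\mathcal K$ is holomorphic for $q<|u|<1/q$, $u\neq1$. It satisfies $\mathcal K(1/u)=-\mathcal K(u)$, and it equals $\sum_k\rho_ku^{-k}$ for $|u|>1$.

Let $\kappa_0$ and $\kappa_2$ be the averages of $1/\vp'$ and of $\vp'''/(\vp')^2$ over a circle inside the annulus. Taylor's formula at the point $ae^{\varepsilon/2}$ gives
\[
\mathcal K(e^\varepsilon)=-\frac{\kappa_0}\varepsilon+\frac{\kappa_2}{24}\,\varepsilon+O(\varepsilon^3).
\]
Hence there are coefficients $\omega_k$ such that
\[
\mathcal K(u)=\frac{\kappa_0}2\,\frac{1+u}{1-u}+\sum_{k\geq1}\omega_k(u^k-u^{-k}),\qquad 2\sum_{k\geq1}k\omega_k=\frac{\kappa_0}{12}+\frac{\kappa_2}{24}.
\]
For $k\geq1$ we get $\rho_k=-\kappa_0-\omega_k$ and $\rho_{-k}=\omega_k$. Therefore
\[
\mathcal T=-\kappa_0\sum_{k\geq1}\frac{kq^k}{1-q^k}+\sum_{k\geq1}k\omega_k=-\kappa_0G_2+\frac{\kappa_2}{48}.
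\]
Substitute the values of $\kappa_0$ and $\kappa_2$ from Lemma~\ref{lem:kappa} and multiply by $D\log R$. This yields
\[
D\big(-\tfrac12\log\mathcal D\big)=G_2-\tfrac1{48}D\log D^2G_2+\tfrac18D\log R .
\]
It remains to integrate, using $G_2=-\frac1{24}-D\log(q)_\infty$ and $\mathcal D|_{q=0}=1$.
\end{proof}

\section{Closed formulas for the universal series}\label{sec:main}

In this section we prove the main result. We need one fact about the compact symplectic group.

Let $\mathsf U$ be a Haar distributed element of $USp(2n)$ with eigenvalues $\tau_1^{\pm1},\dots,\tau_n^{\pm1}$. By Weyl's integration formula, the variables $y_i=\tau_i+\tau_i^{-1}$ have the joint law
\[
\frac1{n!}\prod_{i<j}(y_i-y_j)^2\prod_{i=1}^n\frac{\sqrt{4-y_i^2}}{2\pi}\,dy_i .
\]
Put $\xi_k=\Tr\mathsf U^k$ for odd $k$, and $\xi_k=\Tr\mathsf U^k+1$ for even $k$.

\begin{proposition}[\cite{DS,HR}]\label{prop:DS}
Every fixed joint moment of $\xi_1,\xi_2,\dots$ is equal, for all sufficiently large $n$, to the corresponding moment of independent centered Gaussian variables with variances $1,2,\dots$.
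\end{proposition}

\begin{theorem}\label{thm:main}
G\"ottsche's series $B_2$ and $B_1$ are given by \eqref{eq:B2} and \eqref{eq:B1}.
\end{theorem}

\begin{proof}
Formula \eqref{eq:B2} was proved in Proposition~\ref{prop:Z}. By Theorem~\ref{thm:integral} and \eqref{eq:measure},
\[
e_n=R^{n(n+1)}\;\mathbb E\big[e^{\mathcal E}\big],\qquad \mathcal E=\sum_{i=1}^nh(y_i)+\frac12\sum_{i,j=1}^nG(y_i,y_j),
\]
where the expectation is taken over $USp(2n)$.

Put $\nu=n+\frac12$ and $\xi(f)=\sum_{k\geq1}\hat f_k\xi_k$. We have $\mathfrak e(f)=\frac12\hat f_0+\sum_{k\geq1}\hat f_{2k}$, so for every polynomial $f$,
\[
\sum_{i=1}^nf(y_i)=\nu\,\mathfrak a(f)-\mathfrak e(f)+\xi(f).
\]
We apply this to $h$ and to both arguments of $G$. Using $H=h-G\mathfrak e$, we get
\[
\mathcal E=\frac{\nu^2}2\,\mathfrak a(G\mathfrak a)+\nu\,\mathfrak a(H)-\mathfrak e(h)+\frac12\mathfrak e(G\mathfrak e)+\xi(H+\nu\,G\mathfrak a)+\frac12\sum_{k,l\geq1}\hat G_{kl}\xi_k\xi_l .
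\]

Fix $N$. Modulo $r^N$ the series $e^{\mathcal E}$ is a polynomial in $\nu$ and in finitely many $\xi_k$, and this polynomial does not depend on $n$. By Proposition~\ref{prop:DS}, for large $n$ its expectation is a Gaussian integral. Since $n(n+1)=\nu^2-\frac14$, we obtain, modulo $r^N$,
\begin{align*}
\log\big(q^{-n(n+1)/2}e_n\big)\equiv{}&\Big(\nu^2-\frac14\Big)\log\frac Rr+\frac{\nu^2}2\,\mathfrak a(G\mathfrak a)+\nu\,\mathfrak a(H)-\mathfrak e(h)+\frac12\mathfrak e(G\mathfrak e)\\
&+\frac12V(H+\nu\,G\mathfrak a,\,H+\nu\,G\mathfrak a)-\frac12\log\mathcal D .
\end{align*}
By \eqref{eq:enlimit} the left-hand side is also congruent to $(\nu-\frac12)\log B_2-\log B_1$. These two polynomials in $\nu$ agree for all large $n$, so their constant terms agree. As $N$ is arbitrary,
\[
\log B_1=-\frac12\log B_2+\frac14\log\frac Rr+\mathfrak e(h)-\frac12\mathfrak e(G\mathfrak e)-\frac12V(H,H)+\frac12\log\mathcal D .
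\]

Here $\mathfrak e(G\mathfrak e)=\frac18G(2,-2)=-\frac18\log(1+16R^2)$. Proposition~\ref{prop:cov} and the symmetry $H_k=H_{-k}$ give
\[
V(H,H)=\sum_{k\geq1}k\,\frac{1+q^k}{1-q^k}\,H_k^2 .
\]
Substituting \eqref{eq:edge} and Proposition~\ref{prop:det}, we arrive at
\[
\log B_1=\log(q)_\infty-\frac12\log B_2+\frac7{48}\log\frac{D^2G_2}q-\frac18\log\frac Rr+\frac1{16}\log(1+16R^2)-\frac12V(H,H).
\]
This is \eqref{eq:B1}.
\end{proof}

The theorem makes every factor in \eqref{eq:GYZ} explicit, and it has the following consequence.

\begin{corollary}
The series $B_1$ and $B_2$ have positive radii of convergence. In particular, for fixed $(S,\mathcal L)$ the values $n_\delta(S,\mathcal L)$ grow at most exponentially in $\delta$.
\end{corollary}

\begin{proof}
The functions $\log J$ and $H$ are holomorphic in $(s,r)$ near $\{|s|=1\}\times\{0\}$. Hence the $H_k$ decay exponentially in $k$, uniformly for small $r$, and the right-hand sides of \eqref{eq:B2} and \eqref{eq:B1} are holomorphic near the origin. The second claim follows from \eqref{eq:GYZ}, since $t$ is a holomorphic coordinate at $q=0$.
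\end{proof}

\appendix
\section{Around the Weierstrass function}\label{sec:app}

Let $G_4$ and $G_6$ be the Eisenstein series normalized, like $G_2$, so that the coefficient of $q$ is $1$. The Weierstrass function of the lattice $2\pi\ii\Z+\Z\log q$ satisfies
\[
\Big(\frac{d\wp}{d\varepsilon}\Big)^2=4\wp^3-20G_4\wp-\frac73G_6 .
\]
Ramanujan's identities give $D^2G_2=8G_2^3-10G_2G_4+\frac7{12}G_6$.

\begin{lemma}\label{lem:phi}
Let $r$ be small and positive.
\begin{enumerate}
\item[(a)] The function $\vp$ is meromorphic on $\C^*$, with simple poles at the odd powers of $r$. It satisfies $\vp(1/s)=-\vp(s)$ and $\vp(qs)=\vp(s)+1$. For $s=re^\varepsilon$ we have $\vp=-1/\varepsilon+O(1)$ and $\vp'=\wp(\varepsilon)+2G_2$.
\item[(b)] We have $D\vp=\frac12\vp''-\vp\vp'$.
\item[(c)] Modulo $q^\Z$, the critical points of $\vp$ are two points $s_+^{\pm1}$ of the unit circle, with $s_+=\ii+O(r)$. We have $\vp(s_+)=2\ii R$ and $\vp''(s_+)=2\ii\sqrt{D^2G_2}$.
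\item[(d)] The function $\vp$ maps the unit circle two-to-one onto $\mathcal I=[-2\ii R,2\ii R]$. It maps the annulus $q<|s|<1$ conformally onto the complement of $\mathcal I\cup(\mathcal I+1)$ in the Riemann sphere.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from the expansion
\[
\vp(s)=\sum_{n\geq0}\Big(\frac{r^{2n+1}s}{1-r^{2n+1}s}-\frac{r^{2n+1}/s}{1-r^{2n+1}/s}\Big)
\]
and the standard Fourier series of $\wp$.

By the Jacobi triple product, $\vp=-\theta'/\theta$ with $\theta=\sum_{n\in\Z}(-1)^nq^{n^2/2}s^n$. The heat equation $D\theta=\frac12\theta''$ gives (b).

At $s=e^{\ii\vartheta}$ the function $\vp/(2\ii r)$ is a small real analytic perturbation of $\sin\vartheta$. So it has exactly two critical points on the circle, and they exhaust the zeros of the elliptic function $\vp'$. At these points $\wp=-2G_2$, and therefore
\[
(\vp'')^2=-32G_2^3+40G_2G_4-\tfrac73G_6=-4D^2G_2 .
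\]
The sign of the square root is fixed by the leading term $\vp''(s_+)\sim2\ii r$. By (b) we have $D(\vp(s_+))=\frac12\vp''(s_+)$, so $\vp(s_+)=2\ii R$ by \eqref{eq:R}. This proves (c) and the first claim of (d).

The annulus contains one simple pole of $\vp$, and its boundary circles are mapped onto $\mathcal I$ and $\mathcal I+1$. By the argument principle, every value outside these slits is taken exactly once. A value on a slit is not taken in the open annulus, since otherwise some nearby value outside the slits would be taken twice.
\end{proof}

\begin{lemma}\label{lem:kappa}
The averages $\kappa_0$ of $1/\vp'$ and $\kappa_2$ of $\vp'''/(\vp')^2$ over a circle in the annulus $q<|s|<1$ are
\[
\kappa_0=-\frac1{D\log R},\qquad \kappa_2=6+\kappa_0\,D\log D^2G_2 .
\]
\end{lemma}

\begin{proof}
Let $g$ be one of these two elliptic functions. Integrate $g\vp\,ds/s$ over the boundary of a fundamental annulus and use $\vp(qs)=\vp(s)+1$. This shows that the average of $g$ is minus the sum of the residues of $g\vp\,ds/s$ in that annulus. Changing $\vp$ by a constant does not affect this sum, because the residues of $g\,ds/s$ add up to zero. So we may take the residues at $s_+$, $s_+^{-1}$ and $r$. The residues at the first two points are equal by symmetry.

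Put $P=2\ii R$, and let $a_j$ be the value at $s_+$ of the $j$-th derivative of $\vp$ with respect to $\log s$. Recall that $DP=a_2/2$. For $g=1/\vp'$ there is no residue at $r$, so $\kappa_0=-2P/a_2=-1/D\log R$.

For $g=\vp'''/(\vp')^2$ the residue at $r$ is $-6$, and the residue at $s_+$ is $P(a_4-a_3^2/a_2)/a_2^2$. Differentiating Lemma~\ref{lem:phi}(b) with respect to $\log s$, we find
\[
(D\vp')(s_+)=\tfrac12a_3-Pa_2,\qquad (D\vp'')(s_+)=\tfrac12a_4-Pa_3 .
\]
The first equation gives $D\log s_+=P-a_3/(2a_2)$. The second then gives $Da_2=\frac12(a_4-a_3^2/a_2)$. Hence
\[
\kappa_2=6-4P\,\frac{Da_2}{a_2^2}=6+2\kappa_0\,D\log a_2,
\]
and $a_2^2=-4D^2G_2$ completes the proof.
\end{proof}

\end{document}
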